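\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{fullpage}

\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Still Sparser Johnson-Lindenstrauss Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
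\maketitle

\begin{abstract}
We study the number $s$ of non-zero entries per column needed by a Johnson-Lindenstrauss transform with error $\eps$, failure probability $\delta$, and the optimal number $O(\eps^{-2}\log(1/\delta))$ of rows. For $\delta\ge\eps^{O(1)}$ we achieve $s=O(\eps^{-1}\sqrt{\log(1/\delta)})$. This improves the $O(\eps^{-1}\log(1/\delta))$ bound of Kane and Nelson (JACM 2014) and answers their question about its optimality in the negative. For all $\delta\le\eps$ we prove that every construction needs $s=\Omega(\eps^{-1}\log(1/\delta)/\sqrt{\log(1/\eps)})$. This improves the bound of Nelson and Nguyen (STOC 2013) by a factor $\sqrt{\log(1/\eps)}$, and matches our construction when $\delta=\eps^{\Theta(1)}$. We also determine the optimal number of rows for every sparsity up to a small multiple of $1/\eps$, and improve the best sparsity bound that depends on the input dimension. For $\delta=\eps^{\omega(1)}$ a gap of $\sqrt{\log(1/\eps)}$ remains, which we relate to a gap in coding theory.
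\end{abstract}

\section{Introduction}\label{sec:intro}

In its distributional form, the lemma of Johnson and Lindenstrauss reads as follows.

\begin{lemma}[JL Lemma \cite{JL84}]\label{lem:jl}
Let $d\ge1$ and $0<\eps,\delta<1/2$. There is a random $k\times d$ matrix $S$ with $k=O(\eps^{-2}\log(1/\delta))$ such that every $x\in\R^d$ satisfies
$$\Pr\left(\left|\|Sx\|^2-\|x\|^2\right|>\eps\|x\|^2\right)\le\delta .$$
\end{lemma}

For large $d$ the number of rows cannot be reduced \cite{JW13,KMN11}. Taking $\delta=1/n^2$ gives a linear map that preserves all distances among $n$ given points. If each column of $S$ has at most $s$ non-zero entries, then computing $Sx$ costs $O(s)$ operations per non-zero entry of $x$, so one wants the \emph{sparsity} $s$ to be as small as possible.

Following work of Achlioptas \cite{Ach03} and of Dasgupta, Kumar and Sarl\'os \cite{DKS10}, Kane and Nelson \cite{KN14} proved Lemma~\ref{lem:jl} with $s=O(\eps^{-1}\log(1/\delta))$. They showed that their constructions need this sparsity, and asked whether every construction with $k=O(\eps^{-2}\log(1/\delta))<d/2$ does. Other proofs of their theorem appear in \cite{CJN18,HT23}. With $k=B\eps^{-2}\log(1/\delta)$ rows, Cohen \cite{Coh16} obtained sparsity $O(\eps^{-1}\log(1/\delta)/\log B)$, and Jagadeesan \cite{Jag19} showed that this tradeoff is essentially tight for the standard construction.

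The best lower bound for arbitrary constructions is due to Nelson and Nguyen \cite{NN13}. For $n$ points it is $s=\Omega(\eps^{-1}\log n/\log(k/\log n))$, provided $\eps>1/\sqrt n$ and $k=O(n/\log(1/\eps))$. For $k=O(\eps^{-2}\log n)$ this is a factor $\log(1/\eps)$ below the bound of \cite{KN14}. H{\o}gsgaard, Kamma, Larsen, Nelson and Schwiegelshohn \cite{HKLNS} extended the lower bound to $d\ll n$, and in that case improved the upper bound to $O(\eps^{-1}(\log n/\log(1/\eps)+\log^{2/3}n\log^{1/3}d))$. To our knowledge, neither side of the $\log(1/\eps)$ gap has moved for unrestricted $d$.

\paragraph{Main Contribution:} We improve both the upper and the lower bound. Write
\begin{equation}\label{eq:params}
p=\ln(1/\delta),\qquad B=\eps^2k/p,\qquad D=\ceil{p/\ln(k/p)} .
\end{equation}
Thus $B=O(1)$ means that the number of rows is optimal, and $D=O(1)$ whenever $\delta\ge\eps^{O(1)}$. If $B$ is at least a large multiple of $D$, we achieve
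$$s=O\left(\ceil{\frac1\eps\sqrt{\frac{pD}{\log(B/D)}}}\right)\qquad\text{(Theorem~\ref{thm:rs}).}$$
In particular, for $\delta\ge\eps^{O(1)}$ the JL lemma holds with $s=O(\eps^{-1}\sqrt{\log(1/\delta)})$, so the answer to the question of \cite{KN14} is no. In the other direction, every construction for large $d$ has
$$s=\Omega\left(\frac1\eps\sqrt{\frac{pD}{\log B}}\right)\quad\text{or}\quad k=\Omega\left(\frac{1}{\eps^2\delta\log(2s)}\right)\qquad\text{(Theorem~\ref{thm:lower}).}$$
The second alternative cannot be removed: every sparsity $s\ge1$ is achievable with
$$k=O\left(\frac1{\eps^2}\left(\log\frac1\delta+\frac1{\delta\log(2s)}\right)\right)\qquad\text{(Theorem~\ref{thm:scales}),}$$
and this is optimal for all $s$ up to a small multiple of $1/\eps$. So the JL lemma even holds with a sparsity that depends only on $\delta$.

The table below shows what these results give for the optimal number of rows and unrestricted $d$. Here $A\ge1$ is any constant, $B$ is a large enough constant depending on $A$, and the implied constants may depend on both.

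\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|l}
Failure probability & Smallest possible sparsity\\ \hline
$\delta\ge 1/\log^2(1/\eps)$ & $\log(2s)=\Theta\left(\min\{1/(\delta\log(1/\delta)),\ \log(1/\eps)\}\right)$\\
$\eps^A\le\delta\le1/\log^2(1/\eps)$ & $s=\Theta\big(\eps^{-1}\sqrt{\log(1/\delta)}\big)$\\
$\delta<\eps^A$ & $\Omega\big(\eps^{-1}\log(1/\delta)/\sqrt{\log(1/\eps)}\big)\le s\le O\big(\eps^{-1}\log(1/\delta)\big)$
\end{tabular}
\end{center}

The upper bound in the last line is that of \cite{KN14}, and we do not close the gap there. We do close it when $B$ is a large multiple of $D^2$ (Remark~\ref{rem:table}). We also show that sparsity
$$O\left(\frac1\eps\left(\frac{\log(1/\delta)}{\log(1/\eps)}+\sqrt{\log(1/\delta)\log d}\right)\right)$$
is always achievable with the optimal number of rows (Theorem~\ref{thm:dim}), which improves the upper bound of \cite{HKLNS}.

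Section~\ref{sec:code} contains the main construction and Section~\ref{sec:hash} the other two. Section~\ref{sec:tight} proves the lower bound, both for distributions and for sets of $n$ points. In Section~\ref{sec:open} we show that raising it further in the last line of the table would give a new upper bound on the size of $q$-ary codes.

\subsection{Our Approach}

In the random constructions of \cite{KN14}, the number of rows shared by two columns is roughly Poisson. The tail of this distribution is what forces $s=\Omega(\eps^{-1}\log(1/\delta))$. We cut off the tail by placing each column inside the graph of a random low-degree polynomial over a finite field. Such graphs are a classical source of sets with small intersections \cite{KS64,DeV07}. The use of codes in sparse JL transforms is due to \cite{KN14}, as is the preliminary step that makes $d$ polynomial in $1/(\eps\delta)$. As observed there, small intersections alone cannot improve the sparsity, because all columns might share a row. We use in addition that a random codeword is unlikely to contain any given small set of rows. The values of the polynomial have only limited independence, but this is enough, since one codeword sees only a few entries of any other.

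The lower bound of \cite{NN13} uses only that two columns have inner product $O(\eps)$. We show that the JL property forces more: the inner product $X$ of two random columns has Gaussian tails with variance $O(\eps^2/p)$, all the way up to $\eps$. Welch's bound \cite{Wel74} says that the $2m$th moment of $X$ is at least $\Omega(m/k)^m$. We prove a version for sparse vectors, in which this much of the moment comes from values $|X|=\Omega(m/s)$. Comparing the two statements for $m=\Theta(D)$ gives the result.

\section{Conventions and Notation}\label{sec:notation}

We write $\|x\|$ for the Euclidean norm of a vector and $\|X\|_p=(\E|X|^p)^{1/p}$ for a real random variable. The letters $c,C$ denote positive universal constants whose values may change. We assume that $\eps$ and $\delta$ are below a small universal constant, and use $p,B,D$ as in Eq.~\eqref{eq:params}, always with $B\ge3$. Random signs are uniform in $\{-1,1\}$ and independent of each other and of everything else.

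\begin{definition}
A matrix $S$ \emph{distorts} $x$ if $|\|Sx\|^2-\|x\|^2|>\eps\|x\|^2$. An \emph{$(\eps,\delta)$-JL distribution} is a distribution over $k\times d$ matrices that distorts each fixed $x$ with probability at most $\delta$. It has \emph{sparsity} $s$ if every column always has at most $s$ non-zero entries.
\end{definition}

For our upper bounds it suffices to build $(O(\eps),O(\delta))$-JL distributions with at most $k$ rows, since we can rescale $\eps,\delta$ and add zero rows.

\begin{definition}
A random vector $w$ is \emph{$\tau$-subgaussian} if $\E e^{\ip{y,w}}\le e^{\tau\|y\|^2/2}$ for all $y$.
\end{definition}

Such a vector has mean zero. If the $w_i$ are independent and $\tau_i$-subgaussian, then $\sum_ix_iw_i$ is $(\sum_ix_i^2\tau_i)$-subgaussian. A real $\tau$-subgaussian $X$ has $\|X\|_p\le C\sqrt{\tau p}$ and $\E e^{X^2/(4\tau)}\le\sqrt2$.

The \emph{block construction} of \cite{KN14} splits the $k$ rows into $s$ equal blocks. Independently for each column and each block, it puts a random sign times $1/\sqrt s$ in one uniformly random row of the block. We call the case $s=1$ \textsc{CountSketch}.

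\begin{fact}[\cite{CCF04,TZ12}]\label{fact:cs}
\textsc{CountSketch} with $k\ge2/(\eps^2\delta)$ rows is an $(\eps,\delta)$-JL distribution.
\end{fact}

Applying \textsc{CountSketch} before another matrix does not increase the sparsity of that matrix. So in upper bounds we may assume $d\le d_0=\ceil{2/(\eps^2\delta)}$.

\section{A Code-Based Construction}\label{sec:code}

Let $Q>1$. Call a random set $G$ \emph{$Q$-spread up to $a$} if $\Pr(A\subseteq G)\le Q^{-|A|}$ for all sets $A$ of size at most $a$, and \emph{$Q$-spread} if this holds for all $A$.

Let $\cF$ be a family of $N$-element subsets of $[k]$. Assume that distinct members share at most $a$ elements, and that a uniformly random member is $Q$-spread up to $a$. Let $s\le N/e$. Independently for each $i\in[d]$, pick $G_i\in\cF$ uniformly, and then pick a uniformly random $s$-element subset of $G_i$. Let $u_i\in\R^k$ have random signs on this subset and zeroes elsewhere. The $i$th column of $S$ is $u_i/\sqrt s$.

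The analysis uses two standard estimates and the usual decoupling identity: for any vectors $w_i$ and a uniformly random set $I$ of indices,
\begin{equation}\label{eq:decouple}
\sum_{i\ne j}x_ix_j\ip{w_i,w_j}=4\E_I\Big\langle\sum_{i\in I}x_iw_i,\ \sum_{j\notin I}x_jw_j\Big\rangle .
\end{equation}

\begin{lemma}\label{lem:spread}
If $w$ has random signs on a $Q$-spread set $G$ and zeroes elsewhere, then $w$ is $(1/\ln Q)$-subgaussian.
\end{lemma}
\begin{proof}
We have
$$\E e^{\ip{y,w}}=\E\prod_{r\in G}\cosh y_r=\sum_A\Pr(A\subseteq G)\prod_{r\in A}(\cosh y_r-1)\le\prod_r\left(1+\frac{\cosh y_r-1}Q\right).$$
For $n\ge1$ we have $Q\ge(\ln Q)^n/n!$ and $(2n)!\ge2^n(n!)^2$, so $Q\cdot(2n)!\ge n!\,(2\ln Q)^n$. Comparing Taylor series, the $r$th factor is at most $\exp(y_r^2/(2\ln Q))$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $w_1,\dots,w_n$ be independent and $\tau$-subgaussian, with $\|w_i\|^2\le a$ always. If $\sum_ix_i^2\le1$, then $V=\|\sum_ix_iw_i\|^2$ satisfies $\|V\|_p\le2a+C\tau p$.
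\end{lemma}
\begin{proof}
Fix $I$ and put $y=\sum_{i\in I}x_iw_i$ and $y'=\sum_{j\notin I}x_jw_j$. Given $y$, the variable $\ip{y,y'}$ is $\tau\|y\|^2$-subgaussian. Since $\E y'=0$, Jensen's inequality gives $\E\|y\|^p\le\E V^{p/2}\le\|V\|_p^{p/2}$. Hence $\|\ip{y,y'}\|_p\le C\sqrt{\tau p\|V\|_p}$. The diagonal terms of $V$ sum to at most $a$, so Eq.~\eqref{eq:decouple} gives
$$\|V\|_p\le a+4C\sqrt{\tau p\|V\|_p}\le a+\tfrac12\|V\|_p+8C^2\tau p .$$
Since $V$ is bounded, we may rearrange.
\end{proof}

\begin{lemma}\label{lem:master}
For every unit vector $x$, with probability at least $1-\delta-d^2/|\cF|$,
$$\left|\|Sx\|^2-1\right|\le\frac Cs\sqrt{\frac{p\,(a+p/\ln Q)}{\ln(N/s)}} .$$
\end{lemma}
\begin{proof}
Let $\cE$ be the event that $G_1,\dots,G_d$ are distinct. It fails with probability at most $d^2/|\cF|$. The columns of $S$ are unit vectors, so $Z=\|Sx\|^2-1$ satisfies $sZ=\sum_{i\ne j}x_ix_j\ip{u_i,u_j}$. Fix $I\subseteq[d]$ and put
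$$y=\sum_{i\in I}x_iu_i,\qquad W=\sum_{j\notin I}x_j\ip{y,u_j},\qquad V_j=\sum_{r\in G_j}y_r^2 .$$

First condition on $y$ and on all the sets $G_i$. This determines $\cE$. The $u_j$ with $j\notin I$ are still independent, and the support of $u_j$ is an $(N/s)$-spread subset of $G_j$. By Lemma~\ref{lem:spread}, $W$ is conditionally subgaussian with parameter $\sum_{j\notin I}x_j^2V_j/\ln(N/s)$. Therefore
\begin{equation}\label{eq:W}
\|\one_\cE W\|_p^2\le\frac{Cp}{\ln(N/s)}\Big\|\sum_{j\notin I}x_j^2\one_\cE V_j\Big\|_{p/2}\le\frac{Cp}{\ln(N/s)}\max_{j\notin I}\|\one_\cE V_j\|_p .
\end{equation}

Now fix $j\notin I$ and condition only on $G_j$. For $i\in I$, let $w_i$ be the restriction of $u_i$ to $G_j$ if $G_i\ne G_j$, and let $w_i=0$ otherwise. The $w_i$ are independent. The support of $w_i$ lies in $G_i$ and has at most $a$ elements. It is therefore $Q$-spread for sets of \emph{all} sizes. On $\cE$ we have $V_j=\|\sum_{i\in I}x_iw_i\|^2$, so Lemmas~\ref{lem:spread} and~\ref{lem:norm} give
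$$\|\one_\cE V_j\|_p\le2a+Cp/\ln Q .$$
Insert this in Eq.~\eqref{eq:W} and average over $I$ using Eq.~\eqref{eq:decouple}. This bounds $\|\one_\cE Z\|_p$ by an expression of the claimed form. Finally, $|\one_\cE Z|$ exceeds $e\|\one_\cE Z\|_p$ with probability at most $e^{-p}=\delta$.
\end{proof}

We now take $\cF$ to be a Reed-Solomon code.

\begin{theorem}\label{thm:rs}
If $B\ge CD$, then for every $d$ there is an $(\eps,\delta)$-JL distribution with $k$ rows and sparsity
$$s=O\left(\ceil{\eps^{-1}\sqrt{pD/\ln(B/D)}}\right).$$
In particular, if $\delta\ge\eps^A$ with $A\ge1$, one can take $k=O(A\eps^{-2}\log(1/\delta))$ and $s=O(\eps^{-1}\sqrt{A\log(1/\delta)})$.
\end{theorem}
\begin{proof}
Assume $d\le d_0$. Let $q$ be the largest power of $2$ with $q^2\le k$, so that $q\ge\sqrt{Bp}/(2\eps)$ and $\ln q\ge\frac13\ln k$. Let $a=18D$. Since $p\ge D$ and $B\ge CD$, we have $a<q$. Index the rows by $\F_q^2$, and let $\cF$ consist of the graphs $\{(\alpha,f(\alpha)):\alpha\in\F_q\}$ of the polynomials $f$ of degree at most $a$. Distinct graphs share at most $a$ points. Any $a$ values of a random $f$ are independent and uniform, so we can take $N=Q=q$.

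Since $k\ge\eps^{-2}$ and $p\le D\ln k$, we have
$$\ln(d^2/\delta)\le3\ln k+3p\le18D\ln q\le\ln|\cF|,\qquad p/\ln q\le3D .$$
So by Lemma~\ref{lem:master}, if $s\le q/e$ then with probability at least $1-2\delta$ the error is at most $(C_1/s)\sqrt{pD/\ln(q/s)}$, for a universal $C_1\ge1$. Choose $s=\lceil2C_1\eps^{-1}\sqrt{pD/\ln(B/D)}\,\rceil$. Then $s\le4C_1\eps^{-1}\sqrt{pD}$, and for $B/D$ large enough,
$$q/s\ge\sqrt{B/D}/(8C_1)\ge(B/D)^{1/4}\ge e .$$
Hence the error is at most $\eps$. For the last claim, $k/p\ge\eps^{-2}$ gives $D\le\ceil{A/2}$.
\end{proof}

\section{Random Hashing Constructions}\label{sec:hash}

In this section we modify the block construction in two ways. The first helps when $\delta$ is large, and the second when $\delta$ is small compared to $1/d$.

\subsection{A random number of blocks}

The hard vector given in \cite{KN14} for the block construction with $b\le1/(2\eps)$ blocks depends on $b$. We show that no vector is hard for many values of $b$, so it pays to choose $b$ at random. We need the following inequality. It is \cite[Theorem 3.3]{GLZ00} combined with the decoupling theorem of \cite{dlPM95}.

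\begin{theorem}[Gin\'e, Lata{\l}a and Zinn]\label{thm:glz}
Let $X_1,\dots,X_n$ be independent. For $i\ne j$ let $H_{ij}$ be a bounded function with $H_{ij}(x,y)=H_{ji}(y,x)$ and $\E H_{ij}(x,X_j)=0$ for all $x,y$. Put
\begin{gather*}
\alpha_1^2=\sum_{i\ne j}\E H_{ij}(X_i,X_j)^2,\qquad \alpha_3^2=\sup_{i,x}\sum_{j\ne i}\E H_{ij}(x,X_j)^2,\qquad \alpha_4=\max_{i\ne j}\sup|H_{ij}|,\\
\alpha_2=\sup\Big\{\sum_{i\ne j}\E H_{ij}(X_i,X_j)f_i(X_i)g_j(X_j)\ :\ \sum_i\E f_i(X_i)^2\le1,\ \sum_j\E g_j(X_j)^2\le1\Big\}.
\end{gather*}
Then for all $t>0$,
$$\Pr\Big(\Big|\sum_{i\ne j}H_{ij}(X_i,X_j)\Big|>t\Big)\le C\exp\left(-c\min\left\{(t/\alpha_1)^2,\ t/\alpha_2,\ (t/\alpha_3)^{2/3},\ (t/\alpha_4)^{1/2}\right\}\right).$$
\end{theorem}

Let $k$ and $b\le k$ be powers of $2$, and put $\kappa=\eps^2k$. On a unit vector $x$, the error of the block construction with $b$ blocks is
$$Z_b=\frac1b\sum_{r=1}^b\sum_{i\ne j}x_ix_j\sigma_{r,i}\sigma_{r,j}\one[h_r(i)=h_r(j)] ,$$
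where the $\sigma_{r,i}$ are random signs and the $h_r(i)$ are independent and uniform in $[k/b]$.

\begin{lemma}\label{lem:scales}
If $\kappa\ge2$ and $b$ ranges over $1,2,4,\dots,2^{M-1}\le k$, then
$\sum_b\Pr(|Z_b|>2\eps)\le C/\kappa+CMe^{-c\kappa}$.
\end{lemma}
\begin{proof}
For a given $b$, call a pair $i\ne j$ \emph{large} if $|x_ix_j|>\eps b$, \emph{small} if $|x_ix_j|\le\eps b/\kappa^2$, and \emph{medium} otherwise. Split $Z_b=Z_b^{\rm l}+Z_b^{\rm m}+Z_b^{\rm s}$ accordingly.

\emph{Large pairs.} A pair collides in some block with probability at most $b^2/k$. Summing a geometric series,
$$\sum_b\Pr(Z_b^{\rm l}\ne0)\le\sum_{i\ne j}\ \sum_{b<|x_ix_j|/\eps}\frac{b^2}k\le\sum_{i\ne j}\frac{2x_i^2x_j^2}{\kappa}\le\frac2\kappa .$$

\emph{Medium pairs.} Let $\gamma_b\le1$ be the sum of $x_i^2x_j^2$ over the medium ordered pairs. A pair is medium for $O(\log\kappa)$ values of $b$, so $\sum_b\gamma_b=O(\log\kappa)$. Given $h$, the variance of $Z_b^{\rm m}$ is
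$$U=\frac4{b^2}\sum_{r=1}^b\ \sum_{i<j\text{ medium}}x_i^2x_j^2\,\one[h_r(i)=h_r(j)] .$$
The indicators are pairwise independent with mean $b/k$. Bonami's inequality \cite[Chapter 9]{OD14} says that $\E f^4\le81(\E f^2)^2$ for a polynomial $f$ of degree $2$ in random signs. Hence
$$\Pr(|Z_b^{\rm m}|>\eps)\le\frac{81\left((\E U)^2+\operatorname{Var}U\right)}{\eps^4}\le\frac{C\gamma_b^2}{\kappa^2}+\frac C\kappa\sum_{i<j\text{ medium}}x_i^2x_j^2\left(\frac{x_ix_j}{\eps b}\right)^2 .$$
For a fixed pair, the last factor is at most $1$ and decreases geometrically with $b$. So the sum over $b$ is $O(1/\kappa)$.

\emph{Small pairs.} Let $\Gamma$ be the matrix with $\Gamma_{ij}=x_ix_j$ on small pairs and zeroes elsewhere. Its Frobenius norm is at most $1$. Apply Theorem~\ref{thm:glz} to the variables $(h_r(i),\sigma_{r,i})$. The kernel between $(r,i)$ and $(r,j)$ is $(\Gamma_{ij}/b)\,\sigma\sigma'\one[h=h']$, and the kernel between different blocks is $0$. Directly, $\alpha_1^2\le1/k$, $\alpha_3^2\le1/(bk)$ and $\alpha_4\le\eps/\kappa^2$. As an operator on $L^2$, the kernel $\sigma\sigma'\one[h=h']$ is $b/k$ times the projection onto functions that are odd in $\sigma$. So $\alpha_2$ is $1/k$ times the operator norm of $\Gamma$, and $\alpha_2\le1/k$. This gives
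$$\Pr(|Z_b^{\rm s}|>\eps)\le Ce^{-c\kappa}+Ce^{-c(\kappa b)^{1/3}}\le Ce^{-c\kappa}+O(1/(\kappa b)) .$$
Summing over $b$ and adding the three bounds proves the lemma.
\end{proof}

\begin{theorem}\label{thm:scales}
For all $s,d\ge1$ there is an $(\eps,\delta)$-JL distribution with sparsity $s$ and
$$k=O\left(\eps^{-2}\left(p+\frac1{\delta\ln(2s)}\right)\right).$$
\end{theorem}
\begin{proof}
Let $k$ be the least power of $2$ with $\kappa\ge C(p+1/(\delta\ln(2s)))$, for a large $C$. If $s\ge k$, use Lemma~\ref{lem:jl}. Otherwise let $M=\lfloor\log_2s\rfloor+1$, pick $b$ uniformly from $\{1,2,4,\dots,2^{M-1}\}$, and use the block construction with $b\le s$ blocks. By Lemma~\ref{lem:scales}, the error exceeds $2\eps$ with probability $O(1/(M\kappa)+e^{-c\kappa})$, which is at most $\delta$.
\end{proof}

\subsection{Conditioning on few collisions}

Now consider the block construction with $s$ blocks of $q$ rows each, and let $\lambda=s/q$. Write its entries as $\eta_{r,i}\sigma_{r,i}/\sqrt s$, where $r\in[k]$ and $\eta_{r,i}\in\{0,1\}$. For a unit vector $x$,
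$$\|Sx\|^2-1=\frac1s\sum_{r=1}^kY_r,\qquad Y_r=\sum_{i\ne j}\eta_{r,i}\eta_{r,j}\sigma_{r,i}\sigma_{r,j}x_ix_j .$$
By symmetry we assume $x_i\ge0$ for all $i$. As in \cite{HKLNS}, we treat large coordinates separately. Call $i$ \emph{heavy} if $x_i>q^{-1/12}$. If exactly two heavy indices $i,j$ have $\eta_{r,i}=\eta_{r,j}=1$, let $P_r=2\sigma_{r,i}\sigma_{r,j}x_ix_j$, and otherwise let $P_r=0$. Put $R_r=Y_r-P_r$.

\begin{lemma}\label{lem:rest}
If $q\ge C$ and $0<\theta\le(\ln q)/80$, then $\E\exp(\pm\theta\sum_rR_r)\le\exp(C\theta^2\lambda)$.
\end{lemma}
\begin{proof}
Each $R_r$ is a quadratic form in the signs of row $r$. Its coefficients are non-negative, non-decreasing functions of $(\eta_{r,i})_i$. So every moment $\E_\sigma R_r^n$ is also non-negative and non-decreasing. Hence $\E_\sigma e^{-\theta R_r}\le\E_\sigma e^{\theta R_r}$, and the latter is non-decreasing in $(\eta_{r,i})_i$. The $\eta_{r,i}$ form independent multinomial vectors, so they are negatively associated \cite{JP83}. For such variables, non-negative non-decreasing functions $f_r$ of disjoint subsets satisfy $\E\prod_rf_r\le\prod_r\E f_r$. Thus
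$$\E\exp\Big(\pm\theta\sum_rR_r\Big)\le\prod_r\E e^{\theta R_r}\le\left(1+\theta^2\E R^2e^{\theta|R|}\right)^k ,$$
where $R=R_1$ and we used $\E R=0$. Since $k=\lambda q^2$, it remains to show $\E R^2e^{\theta|R|}\le C/q^2$.

In one row the $\eta_i$ are independent with mean $1/q$, so $\E R^2\le2/q^2$. This handles the complement of the event $F=\{|R|>1/\ln q\}$.

To bound $\Pr(F)$, split $y=\sum_i\eta_i\sigma_ix_i$ as $y_H+y_L$, the sums over the heavy and the other indices. Let $m_L=\sum_{i\text{ not heavy}}\eta_ix_i^2$. There are at most $q^{1/6}$ heavy indices, so three of them appear in the row with probability at most $q^{-5/2}$. If they do not, then $R=2y_Hy_L+y_L^2-m_L$ and $|y_H|\le\sqrt2$. Both $y_L$ and $m_L$ are sums of independent terms bounded by $q^{-1/12}$, with total mean and variance at most $1/q$. By Bernstein's inequality, for large $q$ each exceeds $1/(10\ln q)$ in absolute value with probability at most $q^{-3}$. Hence $\Pr(F)\le3q^{-5/2}$.

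We always have $|R|\le y^2+2$. Lemma~\ref{lem:spread} shows that $y$ is $(1/\ln q)$-subgaussian, so
$$\E R^{20}e^{10\theta|R|}\le Cq^{1/4}\E e^{(y^2\ln q)/4}\le\sqrt2\,Cq^{1/4} .$$
By H\"older's inequality, $\E\one_FR^2e^{\theta|R|}=O(q^{1/40}\Pr(F)^{9/10})=O(q^{-2})$.
\end{proof}

\begin{theorem}\label{thm:dim}
For every $d\ge2$ there is an $(\eps,\delta)$-JL distribution with $k=O(\eps^{-2}p)$ rows and sparsity $s=O(\eps^{-1}(\sqrt{p\ln d}+p/\ln(1/\eps)))$.
\end{theorem}
\begin{proof}
If $\ln d>p$ this follows from the theorem of \cite{KN14}. Otherwise, for a large constant $C_1$ take
$$s=\ceil{C_1\eps^{-1}\left(\sqrt{p\ln d}+p/\ln(1/\eps)\right)},\qquad q=\ceil{C_1^2p/(\eps^2s)} .$$
Then $s\le3C_1p/\eps$, so $q\ge1/\eps$ and $k=qs=O(\eps^{-2}p)$. Also $\sqrt{p\lambda}\le\eps s/C_1$.

Let $\cE$ be the event that every two columns share at most $a=6\lambda+3\ln d$ rows. The number of shared rows is binomial with mean $\lambda$, so by the Chernoff bound it exceeds $a$ with probability at most $2^{-a}\le d^{-2}$. Thus $\Pr(\cE)\ge1/2$. Our distribution is the block construction conditioned on $\cE$.

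On $\cE$ we have $\sum_rP_r^2\le4a\sum_{i<j}x_i^2x_j^2\le2a$. Given $\eta$, the $P_r$ have fixed magnitudes and independent random signs. By Hoeffding's inequality, $|\sum_rP_r|\le C\sqrt{pa}$ except with probability $\delta/2$. Next apply Lemma~\ref{lem:rest} with $\theta=\min\{\sqrt{p/\lambda},(\ln q)/80\}$. By Markov's inequality, $|\sum_rR_r|\le C(\sqrt{p\lambda}+p/\ln q)$ except with probability $\delta/4$, or $\delta/2$ after conditioning on $\cE$. The sum of the two bounds is $O(\eps s/C_1)$, which is at most $\eps s$ for large $C_1$.
\end{proof}

\begin{remark}
For $n$ points, Theorem~\ref{thm:dim} matches the $\Omega(\eps^{-1}\log n/\log(1/\eps))$ lower bound of \cite{HKLNS}, where that bound applies, once $\log n\ge\log d\cdot\log^2(1/\eps)$. The upper bound of \cite{HKLNS} needs $\log n\ge\log d\cdot\log^3(1/\eps)$ for this.
\end{remark}

\section{Tightness for All Constructions}\label{sec:tight}

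The lower bound in this section assumes nothing about the values of the entries or the dependence between them.

\subsection{A Welch bound for sparse vectors}

All random vectors in this section take finitely many values. We write $\E[X;F]$ for $\E X\one_F$.

\begin{lemma}\label{lem:welch}
Let $w,w'$ be i.i.d.\ random vectors in $\R^k$ with at most $s$ non-zero entries. Let $\mu=\E\|w\|^2>0$ and $Y=\ip{w,w'}$. Then
$$\E\left[Y^2;\ |Y|\ge\frac\mu{4s}\right]\ge\frac{\mu^2}{16k} .$$
\end{lemma}
\begin{proof}
Let $\mu_r=\E w_r^2$ and $\pi_r=\Pr(w_r\ne0)$, so $\sum_r\mu_r=\mu$ and $\sum_r\pi_r\le s$. Let $J$ be the set of $r$ with $\mu_r\ge\mu\pi_r/(2s)$. Then $\sum_{r\in J}\mu_r\ge\mu/2$. Put $Y_J=\sum_{r\in J}w_rw_r'$. By independence and Cauchy-Schwarz,
\begin{align*}
\E Y_J^2&=\sum_{r,r'\in J}(\E w_rw_{r'})^2\ge\sum_{r\in J}\mu_r^2\ge\frac{\mu^2}{4k},\\
\E YY_J&=\sum_{r\in J}\sum_{r'\in[k]}(\E w_rw_{r'})^2\ge\E Y_J^2,\\
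\E|Y_J|&\le\sum_{r\in J}(\E|w_r|)^2\le\sum_{r\in J}\pi_r\mu_r\le\frac{2s}\mu\sum_{r\in J}\mu_r^2\le\frac{2s}\mu\E Y_J^2 .
\end{align*}
Let $F$ be the event $|Y|\ge\mu/(4s)$. Then
$$\E Y_J^2\le\E YY_J\le\frac\mu{4s}\E|Y_J|+\|\one_FY\|_2\|Y_J\|_2\le\frac12\E Y_J^2+\|\one_FY\|_2\|Y_J\|_2 .$$
So $\|\one_FY\|_2^2\ge\frac14\E Y_J^2\ge\mu^2/(16k)$.
\end{proof}

We pass to higher moments by taking symmetric powers, as in \cite{Wel74,Alo09}. The point is that symmetric powers of sparse vectors are again sparse. Define
$$z_m=\frac m{50(s+m)} .$$

\begin{corollary}\label{cor:welch}
Let $u,v$ be i.i.d.\ random vectors in $\R^k$ with at most $s$ non-zero entries, and let $X=\ip{u,v}$. Let $\cG$ be a set of vectors of squared norm at least $1/2$, with $\Pr(u\in\cG)\ge1/2$. Then for every integer $1\le m\le k$,
\begin{equation}\label{eq:welch}
\E\left[X^{2m};\ u,v\in\cG,\ |X|\ge z_m\right]\ge\left(\frac m{1400k}\right)^m .
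\end{equation}
\end{corollary}
\begin{proof}
Let $w$ have one coordinate $\one[u\in\cG]\binom m\alpha^{1/2}u^\alpha$ for each monomial $u^\alpha$ of degree $m$, where $\binom m\alpha$ is the multinomial coefficient. Define $w'$ from $v$ in the same way. Then $\ip{w,w'}=\one[u,v\in\cG]X^m$ and $\mu=\E\|w\|^2\ge2^{-m-1}$. The dimension of $w$ is $k'=\binom{k+m-1}m\le(2ek/m)^m$. It has at most $s'=\binom{s+m-1}m\le(e(s+m)/m)^m$ non-zero entries. Now apply Lemma~\ref{lem:welch}, noting that
$$\frac\mu{4s'}\ge\left(\frac m{16e(s+m)}\right)^m\ge z_m^m,\qquad\frac{\mu^2}{16k'}\ge\left(\frac m{512ek}\right)^m\ge\left(\frac m{1400k}\right)^m .\qedhere$$
\end{proof}

\subsection{The hard input vectors}

Let $d\ge2/(\eps^2\delta)$. Let $\xi_1,\xi_2,\dots$ and $\xi_1',\xi_2',\dots$ be independent and uniform in $\{\pm e_1,\dots,\pm e_d\}$, and put
$$x_{t,t'}=\frac1{\sqrt{2t}}\sum_{i=1}^t\xi_i+\frac1{\sqrt{2t'}}\sum_{j=1}^{t'}\xi_j' .$$
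Let $T$ be the set of $t\in\{1,2,4,\dots\}$ with $1/(200s)\le3\eps t<2$, so that $1\le|T|\le C\ln(2s)$. Our hard distribution $\nu$ outputs, with probability $1/3$ each, the vector $\xi_1$, the vector $x_{1,t}$ for uniform $t\in[\ceil p]$, or the vector $x_{t,t}$ for uniform $t\in T$.

In this subsection, fix a $k\times d$ matrix $S$ of sparsity $s$ that distorts $x\sim\nu$ with probability at most $\delta$. Put $u_i=S\xi_i$, $v_j=S\xi_j'$, $u=u_1$, $v=v_1$ and $X=\ip{u,v}$. Define
$$\phi(t,t')=\Pr\Big(\Big|\sum_{i\le t,\,j\le t'}\ip{u_i,v_j}\Big|>3\eps\sqrt{tt'}\Big).$$

\begin{lemma}\label{lem:tests}
We have $\Pr(|\|u\|^2-1|>\eps)\le3\delta$ and $\sum_{t\in T}\phi(t,t)\le8\delta|T|$. Also $\phi(1,t)\le\sqrt\delta$ for all $t\le\ceil p$.
\end{lemma}
\begin{proof}
Each of the three parts of $\nu$ is distorted with probability at most $3\delta$. This gives the first claim. The vector $x=x_{t,t'}$ is the image of a unit vector under \textsc{CountSketch} with $d$ rows. By Fact~\ref{fact:cs}, $|\|Sx\|^2-1|\le3\eps$ except with probability $\delta+\Pr(S\text{ distorts }x)$. Negating every $\xi_j'$ gives a vector $\bar x$ with the same distribution, and
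$$\|Sx\|^2-\|S\bar x\|^2=\frac2{\sqrt{tt'}}\sum_{i,j}\ip{u_i,v_j} .$$
So $\phi(t,t')\le2\delta+2\Pr(S\text{ distorts }x_{t,t'})$. Summing over $t\in T$ gives the second claim. Summing over $t\le\ceil p$ gives $\sum_t\phi(1,t)\le8\delta\ceil p\le\sqrt\delta$.
\end{proof}

The unbalanced vectors $x_{1,t}$ control the small values of $X$.

\begin{lemma}\label{lem:small}
Let $\beta=36\eps^2/p$. Then $\Pr(|X|>z)\le2e^{-z^2/\beta}$ for $0<z\le3\eps$.
\end{lemma}
\begin{proof}
Let $t=\ceil{9\eps^2/z^2}\le18\eps^2/z^2$. If $t>\ceil p$, then $z^2/\beta<1/4$ and the claim is trivial. Otherwise, note that $tz\ge3\eps\sqrt t$. By Jensen's inequality,
$$\Pr(X>z)^t\le\E_u\left[\Pr_v(\ip{u,v}>z)^t\right]=\Pr(\ip{u,v_j}>z\text{ for all }j\le t)\le\phi(1,t)\le e^{-p/2} .$$
So $\Pr(X>z)\le e^{-p/(2t)}\le e^{-z^2/\beta}$, and $X$ is symmetric.
\end{proof}

The balanced vectors $x_{t,t}$ control the large values. Testing at many dyadic scales is also the method of Li and Liu \cite{LL22} for subspace embeddings.

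\begin{lemma}\label{lem:large}
If $\delta\ln(2s)\le c$, then there is a set $\cG$ of vectors of squared norm in $[1/2,2]$, with $\Pr(u\in\cG)\ge1/2$, such that
$$\E\left[X^2;\ u,v\in\cG,\ |X|\ge z_1,\ |X|>3\eps\right]\le C\eps^2\delta\ln(2s) .$$
\end{lemma}
\begin{proof}
For $t\in T$, call two vectors \emph{$t$-adjacent} if their inner product exceeds $3\eps t$ in absolute value. Let $\psi_t$ be the probability that $u_i$ and $v_j$ are $t$-adjacent for some $i,j\le t$. This event does not depend on the signs of the $\xi_i,\xi'_j$. When it occurs, fix such a pair $i,j$ and all the other signs. Then $\pm\ip{u_i,v_j}$ is a signed average of the four values of $\sum_{i',j'\le t}\ip{u_{i'},v_{j'}}$ given by the two remaining signs. One of these values exceeds $3\eps t$ in absolute value. Hence $\psi_t\le4\phi(t,t)$, and
$$\Psi:=\sum_{t\in T}\psi_t\le32\delta|T|\le C\delta\ln(2s)\le1/8 .$$

Call a vector \emph{$t$-popular} if it is $t$-adjacent to $v$ with probability more than $1/t$. Such a vector is $t$-adjacent to one of $v_1,\dots,v_t$ with probability at least $1/2$. So $u$ is $t$-popular with probability at most $2\psi_t$. Let $\cG$ consist of the vectors of squared norm in $[1/2,2]$ that are not $t$-popular for any $t\in T$. Then $\Pr(u\notin\cG)\le3\delta+2\Psi\le1/2$.

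Let $\rho_t$ be the probability that $u,v$ lie in $\cG$ and are $t$-adjacent. Let $N_t$ count the pairs $(u_i,v_j)$ with $i,j\le t$ that have this property, so $\E N_t=t^2\rho_t$. Two pairs that share exactly one vector both have it with probability at most $\rho_t/t$. Therefore $\E N_t^2\le3\E N_t+(\E N_t)^2$, and by Cauchy-Schwarz,
$$\psi_t\ge\Pr(N_t>0)\ge\frac{\E N_t}{3+\E N_t} .$$
Since $\psi_t\le1/2$, this gives $t^2\rho_t\le6\psi_t$.

On the event in the statement we have $1/(100s)\le|X|\le2$ and $|X|>3\eps$. So $3\eps t<|X|\le6\eps t$ for some $t\in T$. The expectation is thus at most $\sum_{t\in T}36\eps^2t^2\rho_t\le216\eps^2\Psi$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:lower}
Let $B\ge3$ and $d\ge2/(\eps^2\delta)$. Suppose there is an $(\eps,\delta)$-JL distribution over $k\times d$ matrices with sparsity $s$. Suppose also that
$$\text{(a)}\ \ p\ge40\ln(k/p)\qquad\text{or}\qquad\text{(b)}\ \ k\le\frac c{\eps^2\delta\ln(2s)} .$$
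Then $s\ge c\,\eps^{-1}\sqrt{pD/\ln B}$. In place of the distribution, it suffices to have one matrix of sparsity $s$ that distorts $x\sim\nu$ with probability at most $\delta$.
\end{theorem}
\begin{proof}
By averaging, a JL distribution provides such a matrix. We first find an integer $m$ with $D/160\le m\le k$, and a set $\cG$ as in Corollary~\ref{cor:welch}, for which the values $|X|>3\eps$ contribute at most $\frac12(m/(1400k))^m$ to the left side of Eq.~\eqref{eq:welch}. Let $L=\ln(k/p)\ge1$.

If (a) holds, take $m=\lfloor p/(40L)\rfloor$, and let $\cG$ be the set of all vectors of squared norm in $[1/2,2]$. By Lemma~\ref{lem:tests}, $\Pr(u\in\cG)\ge1/2$ and the contribution is at most $4^m\phi(1,1)\le4^me^{-p/2}$. So it suffices that $m\ln(11200k/m)\le p/2$. The left side increases with $m$ for $m\le k$, so it is at most
$$\frac p{40L}\left(L+\ln L+\ln448000\right)\le\frac{16p}{40}<\frac p2 .$$

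If (a) fails, then $D\le40$ and (b) holds. Take $m=1$. Since $\delta\ln(2s)\le c/(\eps^2k)\le c$, Lemma~\ref{lem:large} applies and provides $\cG$. The contribution is at most $Cc/k$, which is below $1/(2800k)$ for small $c$.

Now let $X'=|X|\one[|X|\le3\eps]$. By Lemma~\ref{lem:small}, $\Pr(X'\ge z)\le2e^{-z^2/\beta}$ for all $z>0$. Integrating gives $\E(X')^{4m}\le2(2m)!\,\beta^{2m}\le2(2m\beta)^{2m}$. By Eq.~\eqref{eq:welch} and Cauchy-Schwarz,
\begin{equation}\label{eq:compare}
\frac12\left(\frac m{1400k}\right)^m\le\E\left[(X')^{2m};\ X'\ge z_m\right]\le2(2m\beta)^me^{-z_m^2/(2\beta)} .
\end{equation}
The middle term is positive, so $z_m\le3\eps<1/100$. This forces $m<s$, and thus $z_m\ge m/(100s)$. Since $\beta k=36B$, taking logarithms in Eq.~\eqref{eq:compare} gives
$$\frac p{72\eps^2}\left(\frac m{100s}\right)^2\le\frac{z_m^2}{2\beta}\le Cm\ln B .$$
So $s^2\ge c\,\eps^{-2}pm/\ln B$, and $m\ge D/160$.
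\end{proof}

Like the bound of \cite{NN13}, ours also holds for linear maps that may depend on the input points. Sampling a hard point set from a hard distribution is the approach of Larsen and Nelson \cite{LN16}.

\begin{corollary}\label{cor:metric}
Let $n$ be large and $\eps^{-2}\ln n\le k\le n^{1/16}$. There is a set of at most $n$ points such that every matrix with $k$ rows that distorts none of their differences has a column with
$$\Omega\left(\frac{\eps^{-1}\log n}{\sqrt{\log(2\eps^2k/\ln n)\cdot\log(k/\ln n)}}\right)$$
non-zero entries. For $k=O(\eps^{-2}\log n)$ this is $\Omega(\eps^{-1}\log n/\sqrt{\log(1/\eps)})$.
\end{corollary}
\begin{proof}
Take $\delta=n^{-1/8}$ and $d=d_0\le3n^{3/16}$, so $B=8\eps^2k/\ln n$. Let $s$ be the largest integer below the bound of Theorem~\ref{thm:lower}. Then $s\le k$, and we may assume $s\ge1$. Condition (b) holds for large $n$. So for every matrix $S$ of sparsity $s$, the set of vectors that $S$ distorts has $\nu$-measure more than $\delta$. Each such set is a union of two halfspaces in the variables $x_ix_j$, so these sets have VC dimension $O(d^2)$. By \cite{HW87}, in a family of VC dimension $V$, all sets of measure more than $\delta$ can be hit by $O((V/\delta)\log(V/\delta))$ points. Here that is $O(n^{1/2}\log n)$ points. Take these points and the origin.
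\end{proof}

\begin{remark}\label{rem:table}
We check the tightness claims of Section~\ref{sec:intro}, for large $d$.

\emph{The table.} Let $B$ be constant and $\eps$ small in terms of $B$. If (b) fails then $\ln(2s)=\Omega(1/(\delta p))$. If it holds then $s=\Omega(\eps^{-1}\sqrt{pD})$. This gives the lower bound in the first line. When $\delta\le1/\log^2(1/\eps)$, the quantity $1/(\delta p)$ is much larger than $\ln(p/\eps)$, so $s=\Omega(\eps^{-1}\sqrt{pD})$ in both cases. This gives the other two lower bounds. The upper bounds in the first two lines come from Theorems~\ref{thm:rs} and~\ref{thm:scales}.

\emph{More rows.} Let $\delta\le\eps$ and $CD^2\le B\le\delta^{-1/2}$. If (b) fails then $\ln(2s)>c\delta^{-1/2}/p$, so again $s\ge p/\eps$. Also $\ln(B/D)\ge\frac12\ln B$ and $\ln(k/p)\le3p$. Theorems~\ref{thm:rs} and~\ref{thm:lower} therefore show that the smallest sparsity is
$$\Theta\left(\frac{\eps^{-1}p}{\sqrt{\ln B\cdot\ln(k/p)}}\right).$$
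This is the geometric mean of the upper bound of \cite{Coh16} and the lower bound of \cite{NN13}.

\emph{Small sparsity.} Let $s<c/\eps$. Since $k=\Omega(\eps^{-2}p)$ by \cite{JW13,KMN11}, we can add $O(k)$ zero rows to ensure $B\ge3$. Then (b) must fail, for otherwise $\ln B\le p$ and Theorem~\ref{thm:lower} gives $s\ge c/\eps$. So the number of rows in Theorem~\ref{thm:scales} is optimal.
\end{remark}

\section{Open Problems}\label{sec:open}

We have not determined the best sparsity when $k=O(\eps^{-2}\log(1/\delta))$, $\delta=\eps^{\omega(1)}$ and $d$ is unrestricted. This case is tied to a question about codes. Let $\cC\subseteq[q]^N$ be a code in which distinct words agree in at most $a=2N/q$ places, where $a$ is an integer, and write $|\cC|=e^{Ka}$. The Gilbert-Varshamov argument gives codes with $K=\Omega(1)$, and the Singleton bound gives $K=O(\log q)$. As far as we know, the order of neither bound has been improved when $N\to\infty$ for each fixed $q$.

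\begin{theorem}\label{thm:barrier}
Suppose such a code exists with $q\ge C$, $K\ge2$ and $a\ge12\ln q$. Then for some $\eps=\Theta(\sqrt K/q)$ and $p=\Theta(Ka)$, and for every $d$, there is an $(\eps,e^{-p})$-JL distribution with $k=O(\eps^{-2}p)$ and $s=O(\eps^{-1}p/\sqrt K)$.
\end{theorem}
\begin{proof}
View the codewords as $N$-element subsets of $[N]\times[q]$, and put $k=Nq$ and $Q=e^{K/2}$. Thus $|\cC|=Q^{2a}$. We pass to a spread subfamily in the usual way (see \cite{ALWZ21}). Let $\cC_A$ be the set of codewords containing $A$. Choose $A$ maximal under inclusion subject to $|A|\le a$ and $|\cC_A|\ge Q^{-|A|}|\cC|$. Let $\cF=\{G\setminus A:G\in\cC_A\}$, so $|\cF|\ge Q^a$.

Let $A'$ be non-empty and disjoint from $A$, with $|A'|\le a$. If $|A\cup A'|\le a$, then $|\cC_{A\cup A'}|\le Q^{-|A'|}|\cF|$ by maximality. Otherwise $|\cC_{A\cup A'}|\le1\le Q^{-|A'|}|\cF|$. So a random member of $\cF$ is $Q$-spread up to $a$.

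The members of $\cF$ have $N-|A|\ge N/2$ elements. Lemma~\ref{lem:master} with $s=\lfloor N/6\rfloor$ and $p=Ka/12$ gives error at most $\eps=C\sqrt K/q$. We may assume $d\le d_0\le3q^2e^p$, and then $d^2/|\cF|\le9q^4e^{-4p}\le e^{-p}$. Finally $k=aq^2/2=O(\eps^{-2}p)$ and $s\le aq/12=O(\eps^{-1}p/\sqrt K)$.
\end{proof}

So long codes with $K=\Omega(\log q)$ would make Theorem~\ref{thm:lower} tight for arbitrarily small $\delta$. Conversely, raising that bound by an unbounded factor, for constant $B$ and $\delta\to0$, would prove that long codes have $K=o(\log q)$. A lower bound of $\Omega(\eps^{-1}\log(1/\delta))$ would prove $K=O(1)$.

\bigskip

\noindent\textbf{Question:} Let $k=O(\eps^{-2}\log(1/\delta))$, and let $\delta\to0$ for each fixed $\eps$. Where between $\eps^{-1}\log(1/\delta)/\sqrt{\log(1/\eps)}$ and $\eps^{-1}\log(1/\delta)$ does the smallest possible sparsity lie?

\end{document}
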